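\documentclass[10pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\jump}[1]{[\![ #1 ]\!]}
\newcommand{\avg}[1]{\langle #1 \rangle}

\begin{document}

\title{Degasperis--Procesi waves and the general cubic string}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

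\begin{abstract}
  We solve the inverse spectral problem for the cubic string with a
  general mass distribution, extending the solution for finitely many
  point masses given by Lundmark and Szmigielski.
  The result is a third order counterpart of Krein's theorem:
  the strings that possess a Weyl function correspond bijectively,
  and continuously in both directions, to the measures $\mu$ on
  $(0,\infty)$ with $\int d\mu/(1+\lambda)<\infty$.
  The string is recovered as the limit of explicit expressions,
  with an error bound that is the same for all strings.

  For the Degasperis--Procesi equation, we show that the finite positive
  momentum measures are parametrized by their eigenvalues and norming
  constants, and we describe exactly which data occur.
  Every solution with such a momentum is a limit of multi-peakons,
  uniformly in space and time, and it splits into a train of peakons
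  as $t\to\pm\infty$.
  The proofs rest on two stability estimates for the discrete inverse
  problem whose constants do not depend on the number of masses.
\end{abstract}

\section{Introduction}

The Degasperis--Procesi (DP) equation \cite{dp,dhh}
\begin{equation}
  \label{eq:DP}
  m_t + m_x u + 3 m u_x = 0, \qquad m = u-u_{xx},
\end{equation}
is, like the Camassa--Holm (CH) equation, an isospectral flow for a linear
problem in which the momentum $m$ acts as a weight.
For CH that problem is a vibrating string in disguise \cite{bss}.
For DP it is the non-selfadjoint \emph{cubic string}
\begin{equation}
  \label{eq:cubic}
  \begin{gathered}
    -\phi_{yyy} = z\,g\,\phi \quad\text{on $(-1,1)$},\\
    \phi(-1)=\phi_y(-1)=0, \qquad \phi(1)=0,
  \end{gathered}
\end{equation}
introduced by Lundmark and Szmigielski \cite{ls}.
When $g$ consists of $n$ point masses, they recovered it explicitly from
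the Weyl function $W(z)=\phi_y(1;z)/\phi(1;z)$,
and so obtained the $n$-peakon solutions
$u=\sum_{i=1}^n m_i(t)\,e^{-\abs{x-x_i(t)}}$ of \eqref{eq:DP} in closed form.
They left open whether Krein's theorem for ordinary strings with arbitrary
mass distributions \cite{kackrein,dymmckean} has a cubic counterpart.
We show here that it does.

The discrete theory has since been extended to other boundary conditions
\cite{kls}, applied to Novikov's equation \cite{hls},
and connected with Cauchy biorthogonal polynomials \cite{bgs}
and Toda type lattices \cite{chang}; see the survey \cite{ls-survey}.
The strings reconstructed in these works have finitely many masses.
There is also an inverse theory for third order equations with
constant weight (see \cite{bondarenko} and its references),
and an inverse scattering transform for DP with smooth momentum on a
nonzero background \cite{cil}, where soliton resolution has been studied
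\cite{zwf}. These methods need a weight that is regular and strictly positive.
On zero background, DP has unique global weak solutions when $m$ is a finite
positive measure \cite{ely}, and the peakon is orbitally and asymptotically
stable in this class \cite{linliu,molinet}.
To our knowledge, neither the inverse problem nor the long time behaviour
has been settled for general measures of this kind.
For CH both were settled by Eckhardt and Teschl \cite{et},
whose results are the model for our Section~\ref{sec:DP},
and infinite-peakon solutions were constructed from the moment problem in
\cite{cek}.
The uniqueness theorems used there come from selfadjoint theory,
which does not apply to \eqref{eq:cubic}.

The paper has two parts.
Section~\ref{sec:DP} concerns the DP equation.
The spectral data of an $n$-peakon configuration are eigenvalues $\lambda_k$
and residues $b_k$.
We prove that, in a suitable weak distance,
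replacing each $b_k$ by $b_k e^{\theta_k}$ moves the momentum by at most
$\frac12\max_k\abs{\theta_k}/\lambda_k$,
while deleting the pair $(\lambda_k,b_k)$ moves it by at most $2/\lambda_k$
(Theorem~\ref{thm:apriori}).
From the second estimate we deduce that finite positive measures $m$ correspond
bijectively to sequences with $\sum 1/\lambda_k<\infty$ and arbitrary $b_k>0$
(Theorem~\ref{thm:inverse-finite}).
The estimate does not involve the residues, so it is uniform in time.
This gives the resolution of every such solution into peakons
(Theorem~\ref{thm:resolution}).

Sections~\ref{sec:string} and~\ref{sec:inverse} concern the cubic string.
We allow any measure $g$ with $\int_{[0,1)}(1-y)\,dg<\infty$,
a condition without which $W$ does not exist.
Nothing is assumed at $y=-1$, and the spectrum may be continuous.
Using the first estimate, we prove in Theorem~\ref{thm:krein} that these
strings correspond bijectively to the functions
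\begin{equation*}
  W(z) = 1+\int_{(0,\infty)}\frac{z}{z-\lambda}\,d\mu(\lambda),
  \qquad \mu\ge0,\quad \int\frac{d\mu(\lambda)}{1+\lambda}<\infty.
\end{equation*}
Moreover, the formulas of \cite{ls}, applied to the damped measure
$e^{-\eps\lambda}d\mu$, reproduce the string with an error of at most $\eps/2$.

Flows that change one norming constant at a time are a classical tool;
see \cite{pt} for the Schr\"odinger equation and \cite{mckean} for CH.
Our existence proof for strings follows the compactness argument familiar
from the ordinary string \cite{kackrein,kasahara}.
The new ingredient is a set of positivity properties of these flows in the
cubic case (Section~\ref{sec:apriori}), which take the place of selfadjointness.
We do not treat measures that change sign.

\section{Solutions of the DP equation with finite momentum}
\label{sec:DP}

\subsection{The governing equations}

All measures are nonnegative and finite on compact sets,
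and \emph{discrete} means finitely supported.
We write $\norm{m}$ for the total mass of $m$.
\emph{Vague} convergence is tested against compactly supported continuous
functions, and \emph{weak} convergence against bounded continuous functions.

A finite measure $m$ on $\R$ determines the wave profile
$u=\frac12 e^{-\abs{x}}*m$, which satisfies $\abs{u_x}\le u\le\norm{m}/2$.
By a weak solution of the DP equation we mean a distributional solution of
\begin{equation}
  \label{eq:weakDP}
  u_t+\partial_x\Bigl(\tfrac12u^2+\tfrac34\,e^{-\abs{x}}*u^2\Bigr)=0
\end{equation}
that is bounded and Lipschitz on each strip $\R\times[-T,T]$.
With $D=\partial_x-\partial_x^3$, the spatial half of the Lax pair \cite{dhh}
and its adjoint are
\begin{equation}
  \label{eq:lax}
  D\psi=z\,\psi\,m, \qquad D\chi=-z\,\chi\,m.
\end{equation}

\subsection{The wavefunctions $\psi$ and $\chi$}

Let $\kappa(r)=(1-e^{-r})^2$ for $r>0$ and $\kappa(r)=0$ for $r\le0$.
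This function is $C^1$ and Lipschitz, with values in $[0,1]$.
For finite $m$, the solution of the first equation in \eqref{eq:lax}
with $\psi\sim e^x$ at $-\infty$ is defined by the Volterra equation
\begin{equation}
  \label{eq:volterra}
  e^{-x}\psi(x;z)=1-\frac z2\int\kappa(x-t)\,e^{-t}\psi(t;z)\,dm(t).
\end{equation}
Iteration gives
\begin{equation}
  \label{eq:psi-series}
  e^{-x}\psi(x;z)=1+\sum_{p\ge1}\Bigl(-\frac z2\Bigr)^p
  \int\kappa(t_2-t_1)\cdots\kappa(t_p-t_{p-1})\,\kappa(x-t_p)\,dm^p(t),
\end{equation}
where the $p$th integral is at most $\norm{m}^p/p!$.
As $x\to+\infty$, this tends to the entire function
\begin{equation}
  \label{eq:A-series}
  A(z)=1+\sum_{p\ge1}\Bigl(-\frac z2\Bigr)^p
  \int\kappa(t_2-t_1)\cdots\kappa(t_p-t_{p-1})\,dm^p(t).
\end{equation}
The zeros of $A$ are the \emph{eigenvalues} of $m$.
Note that $A'(0)=-\norm{m}/2$, and that $A$ is unchanged when $m$ is replaced
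by its mirror image $\check m$ under $x\mapsto-x$.
If $\check\psi$ is the wavefunction of $\check m$, then
$\chi(x;z)=\check\psi(-x;z)$ solves the adjoint equation,
with $\chi\sim e^{-x}$ at $+\infty$.

\subsection{The $n$-peakon solution}

Now let $m=\sum_{i=1}^n\gamma_i\delta_{x_i}$, with $x_1<\dots<x_n$ and
$\gamma_i=2m_i>0$.
The $n+1$ components of $\R\setminus\{x_1,\dots,x_n\}$ will be called
\emph{gaps}. On the rightmost gap,
\begin{equation*}
  \psi(x;z)=A(z)\,e^x+B(z)+C(z)\,e^{-x}
\end{equation*}
with polynomials $A$, $B$, $C$.

\begin{definition}
  \label{def:UVW}
  Let $\nu$ be a finite measure on $(0,\infty)$ whose moments are all finite.
  Put $U_0=V_0=W_0=1$, and for $k\ge1$
  \begin{gather*}
    U_k=\frac1{k!}\int\prod_{i<l}\frac{(t_i-t_l)^2}{t_i+t_l}\,d\nu^k(t),
    \qquad
    V_k=\frac1{k!}\int t_1\cdots t_k\prod_{i<l}\frac{(t_i-t_l)^2}{t_i+t_l}\,d\nu^k(t),
    \\
    W_k=U_kV_k-U_{k+1}V_{k-1}.
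  \end{gather*}
  Let $K\le\infty$ be the number of points in the support of $\nu$.
  Then $U_k$ and $V_k$ are positive for $k\le K$ and zero for $k>K$.
  If $W_k>0$ for all $k\le K$, define
  \begin{equation}
    \label{eq:explicit}
    m[\nu]=2\sum_{k=1}^K w_k\,\delta_{\xi_k},
    \qquad
    \xi_k=\log\frac{U_k}{V_{k-1}},
    \qquad
    w_k=\frac{U_k^2\,V_{k-1}^2}{W_kW_{k-1}}.
  \end{equation}
  Here the atoms are numbered from the right: $\xi_1>\xi_2>\cdots$.
\end{definition}

We shall use the following results from \cite[Sections~2.7--2.9]{ls}.

\begin{theorem}[Lundmark--Szmigielski]
  \label{thm:LS}
  Let $m$ have exactly $n$ atoms.
  \begin{enumerate}
  \item The polynomial $A$ has $n$ simple zeros $0<\lambda_1<\dots<\lambda_n$, and
    \begin{equation}
      \label{eq:residues}
      -\frac{B(z)}{2zA(z)}=\sum_{k=1}^n\frac{b_k}{z-\lambda_k}
      \qquad\text{with all $b_k>0$}.
    \end{equation}
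  \item Every such list $(\lambda_k,b_k)_{k=1}^n$ comes from exactly one
    measure with $n$ atoms.
    For $\nu=\sum b_k\delta_{\lambda_k}$ one has $W_1,\dots,W_n>0$,
    and that measure is $m[\nu]$.
  \item Replacing $b_k$ by $b_ke^{t/\lambda_k}$ gives the $n$-peakon solution of
    the DP equation with initial momentum $m$.
    As $t\to\pm\infty$, its peakons have heights $1/\lambda_k+o(1)$ and
    positions $t/\lambda_k+a_k^\pm+o(1)$, where
    \begin{equation}
      \label{eq:phases}
      \begin{split}
        a_k^+&=\log b_k+\sum_{i<k}\log\frac{(\lambda_i-\lambda_k)^2}{(\lambda_i+\lambda_k)\lambda_i},
        \\
        a_k^-&=\log b_k+\sum_{i>k}\log\frac{(\lambda_i-\lambda_k)^2}{(\lambda_i+\lambda_k)\lambda_i}.
      \end{split}
    \end{equation}
  \end{enumerate}
\end{theorem}

Since the zeros are simple and the inverse map is given by \eqref{eq:explicit},
the change of variables $(x_i,\gamma_i)\mapsto(\lambda_k,b_k)$ is a diffeomorphism.

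\subsection{Varying one residue}
\label{sec:flow}

In this section and the next, $m$ is discrete.
Fix an index $k$, write $\lambda=\lambda_k$ and $c=-2\lambda A'(\lambda)$, and set
\begin{equation}
  \label{eq:fhv}
  f(x)=\psi(x;\lambda),\qquad h(x)=\frac{\chi(x;\lambda)}{c},\qquad v=f'h-fh'.
\end{equation}
We write $v_k$ for $v$ when the index matters.
By \eqref{eq:residues}, $b_k=B(\lambda)/c$.
On the rightmost gap
\begin{equation}
  \label{eq:rightgap}
  f=B(\lambda)+C(\lambda)e^{-x},\qquad h=e^{-x}/c,\qquad v=b_ke^{-x}.
\end{equation}
On the leftmost gap $f=e^x$, the function $h$ is a combination of $1$ and $e^x$,
and $v$ is a multiple of $e^x$.

Let $\jump{\cdot}$ denote the jump of a function at an atom $x_i$,
and $\avg{\cdot}$ the mean of its two one-sided limits there.
The functions $f$ and $h$ are $C^1$, and
\begin{equation}
  \label{eq:jumps}
  \jump{f''}=-\lambda\gamma_if,\qquad
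  \jump{h''}=\lambda\gamma_ih,\qquad
  \jump{v'}=-2\lambda\gamma_ifh.
\end{equation}
Our computations are organized around the symmetric bracket
\begin{equation}
  \label{eq:bracket}
  [p,q]=p''q-p'q'+pq''-pq,
  \qquad
  [p,q]'=-(Dp)\,q-p\,(Dq).
\end{equation}
Its algebraic properties are collected in Appendix~\ref{sec:app}.
For $x$ in a gap and $\psi=\psi(\cdot\,;z)$, define
\begin{gather*}
  I=\int_{-\infty}^x\psi h\,dm,\qquad
  J=\int_{-\infty}^x\psi f\,dm,\qquad
  P=\lambda\int_{-\infty}^xfh\,dm,\\
  \alpha=\Bigl(2\lambda\int_{-\infty}^xf^2\,dm\Bigr)^{1/2},\qquad
  \beta=\Bigl(2\lambda\int_x^\infty h^2\,dm\Bigr)^{1/2}.
\end{gather*}
These quantities are constant on each gap.
The brackets $[\psi,h]$ and $[\psi,f]$ vanish on the leftmost gap,
and $[h,h]$ vanishes on the rightmost one.
Integrating \eqref{eq:bracket} therefore gives
\begin{gather}
  \label{eq:brackets1}
  [\psi,h]=(\lambda-z)I,\qquad [\psi,f]=-(\lambda+z)J,\\
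  \label{eq:brackets2}
  [f,h]=0,\qquad [f,f]=-\alpha^2,\qquad [h,h]=-\beta^2.
\end{gather}
On the rightmost gap $[\psi,h]=2A(z)/c$ and $[f,f]=-B(\lambda)^2$, so
\begin{equation}
  \label{eq:totals}
  I(\infty)=\frac{2A(z)}{c\,(\lambda-z)},\qquad
  P(\infty)=1,\qquad
  B(\lambda)^2=2\lambda\int f^2\,dm.
\end{equation}

\begin{proposition}
  \label{prop:flow}
  Let a dot denote the derivative with respect to $\theta=\log b_k$,
  with all other spectral data fixed. Then
  \begin{equation}
    \label{eq:flow}
    \dot x_i=v(x_i),\qquad \dot\gamma_i=-2\gamma_i\avg{v'}(x_i),
  \end{equation}
  and on the gaps
  \begin{equation}
    \label{eq:psidot}
    \dot\psi=z\,(fI-hJ).
  \end{equation}
\end{proposition}

\begin{proof}
  We let the dot stand for the derivative along the vector field
  \eqref{eq:flow}, and identify this field with $\partial/\partial\theta$ at the end.
  By \eqref{eq:psi-series}, $\psi$ is $C^1$ in $x$, $x_i$ and $\gamma_i$ jointly.
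  Differentiating $D\psi=z\sum\gamma_i\psi(x_i)\delta_{x_i}$, we find that
  $\dot\psi$ is continuous, vanishes for $x<x_1$, lies in $\ker D$ on each gap,
  and satisfies
  \begin{equation}
    \label{eq:linearized}
    \jump{\dot\psi'}=z\gamma_iv\psi,\qquad
    \jump{\dot\psi''}=-z\gamma_i\bigl(\dot\psi+v\psi'-2\avg{v'}\psi\bigr).
  \end{equation}
  These conditions determine $\dot\psi$.

  The function $\eta=fI-hJ$ also vanishes for $x<x_1$ and lies in $\ker D$
  on each gap.
  From $\jump{I}=\gamma_i\psi h$, $\jump{J}=\gamma_i\psi f$, \eqref{eq:jumps}
  and the rule $\jump{pq}=\jump{p}\avg{q}+\avg{p}\jump{q}$ we get
  \begin{equation*}
    \jump{\eta}=0,\qquad \jump{\eta'}=\gamma_iv\psi,\qquad
    \jump{\eta''}=\gamma_i\avg{v'}\psi-\gamma_i\lambda\avg{fI+hJ}.
  \end{equation*}
  By \eqref{eq:brackets1} and \eqref{eq:id2},
  $\lambda(fI+hJ)=z\eta+\psi'v-\psi v'$.
  Hence $z\eta$ satisfies \eqref{eq:linearized}, which proves \eqref{eq:psidot}.

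  On the rightmost gap, \eqref{eq:psidot}, \eqref{eq:rightgap} and
  \eqref{eq:totals} give $\dot A(z)=0$ and $\dot B(z)=2zA(z)b_k/(\lambda-z)$.
  So the eigenvalues are stationary, and the derivative of \eqref{eq:residues}
  is $b_k/(z-\lambda_k)$.
  This says that $\dot b_k=b_k$ and that $\dot b_l=0$ for $l\ne k$.
\end{proof}

The flow has a compact expression in terms of
\begin{equation*}
  \B=\partial_x(1-\partial_x^2)(4-\partial_x^2),
\end{equation*}
which is one of the Hamiltonian operators of the DP equation \cite{dhh}.

\begin{corollary}
  \label{cor:mdot}
  In the sense of distributions, $\dot m=-\frac1{3\lambda}\B(fh)$.
\end{corollary}

\begin{proof}
  On each gap, $p=fh$ is a combination of the functions $e^{lx}$ with
  $l=0,\pm1,\pm2$. Thus $\B p=0$ there, and
  \begin{equation*}
    p'''=p'+3f''h'+3f'h'',\qquad p''''=p''+6f'h'+6f''h''.
  \end{equation*}
  By \eqref{eq:jumps}, $p$ is $C^2$, while $\jump{p'''}=3\lambda\gamma_iv$
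  and $\jump{p''''}=6\lambda\gamma_i\avg{v'}$. Therefore
  $\B p=3\lambda\sum\bigl(\gamma_i\dot x_i\delta'_{x_i}-\dot\gamma_i\delta_{x_i}\bigr)
  =-3\lambda\dot m$.
\end{proof}

\subsection{A priori estimates}
\label{sec:apriori}

For large $k$ the eigenfunctions $f$ and $h$ oscillate, and their product
changes sign. Their Wronskian $v$ behaves much better.

\begin{lemma}
  \label{lem:positive}
  We have $v>0$ on $\R$, and $\abs{v'}\le v''$ on each gap. Moreover,
  \begin{equation}
    \label{eq:sumv}
    \sum_{k=1}^nv_k(x)\le1\qquad(x\in\R).
  \end{equation}
\end{lemma}

\begin{proof}
  On a bounded gap $\alpha$ and $\beta$ are positive,
  because $f(x_1)\ne0$ and $h(x_n)\ne0$.
  By \eqref{eq:brackets2} and \eqref{eq:id3}, on such a gap
  \begin{equation*}
    v=Xe^x+Y+Ze^{-x},\qquad 4XZ-Y^2=\alpha^2\beta^2>0.
  \end{equation*}
  This expression has no real zeros, and its sign is the common sign of $X$ and $Z$.
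  Since $v$ is continuous and equals $b_ke^{-x}$ for $x\ge x_n$,
  it is positive on $[x_1,\infty)$, and hence also on the leftmost gap.
  So $X,Z\ge0$ on every gap, which gives $\abs{v'}\le v''$.

  By \eqref{eq:explicit}, multiplying all the residues by $e^a$ translates $m$ by $a$.
  In view of \eqref{eq:flow}, this means that $\sum_kv_k(x_i)=1$ for every $i$.
  The sum is convex on each gap and tends to zero at $\pm\infty$,
  so \eqref{eq:sumv} follows.
\end{proof}

\begin{lemma}
  \label{lem:product}
  Everywhere on $\R$,
  \begin{equation}
    \label{eq:product}
    \abs{fh}\le\tfrac32\,v,\qquad f^2\le2\lambda\int f^2\,dm.
  \end{equation}
\end{lemma}

\begin{proof}
  We first show that on the gaps
  \begin{equation}
    \label{eq:riccati}
    f\,(f-f')\le\alpha\abs{f},\qquad h\,(h+h')\le\beta\abs{h}.
  \end{equation}
  Put $q=f-f'$. The relation $[f,f]=-\alpha^2$ reads $2fq'=\alpha^2-q^2$.
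  Suppose that the first inequality fails at $x$.
  After changing the sign of $f$ if necessary, we have $f(x)>0$ and $q(x)>\alpha(x)$.
  Let $(x_*,x]$ be the largest interval of this form on which $f>0$.
  As $\alpha$ is nondecreasing, $q$ is decreasing at every point of this interval
  where $q>\alpha(x)$. Hence $q\ge q(x)>0$ on the whole interval.
  This is impossible, because $q=0$ on the leftmost gap,
  while $q(x_*)=-f'(x_*)\le0$ if $x_*$ is finite.
  The second inequality in \eqref{eq:riccati} is the first one for $\check m$.

  By \eqref{eq:brackets2} and \eqref{eq:id1}, $v^2=\alpha^2h^2+\beta^2f^2$.
  At points of the gaps where $fh\ne0$, we therefore have
  \begin{equation*}
    2-\frac{v}{fh}=\frac{f-f'}{f}+\frac{h+h'}{h}
    \le\frac{\alpha}{\abs{f}}+\frac{\beta}{\abs{h}}
    \le\frac{\sqrt2\,v}{\abs{fh}}.
  \end{equation*}
  Thus $2\abs{fh}\le(1+\sqrt2)v\le3v$, and this extends to the atoms by continuity.

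  At a critical point of $f$, \eqref{eq:riccati} gives $\abs{f}\le\alpha(\infty)$.
  The limits of $\abs{f}$ at $-\infty$ and $+\infty$ are $0$ and
  $\abs{B(\lambda)}=\alpha(\infty)$. This proves the second part of \eqref{eq:product}.
\end{proof}

\begin{lemma}
  \label{lem:integral}
  Let $\theta=\log b_k$ run through $\R$, with all other spectral data fixed.
  Then for every $x$
  \begin{equation*}
    \int_{-\infty}^\infty v(x)\,d\theta\le4.
  \end{equation*}
\end{lemma}

\begin{proof}
  Consider $R=P+\frac12v'$. By \eqref{eq:jumps} it has no jumps at the atoms,
  and on the gaps $R'=\frac12v''\ge\frac12\abs{v'}$.
  So $R$ increases from $R(-\infty)=0$ to $R(\infty)=1$.
  Since $v$ vanishes at $\pm\infty$,
  \begin{equation}
    \label{eq:vR}
    v\le2\min(R,1-R)\le4R(1-R).
  \end{equation}

  We next compute $\dot R$ at a point of a gap. We claim that
  \begin{equation}
    \label{eq:fhdot}
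    \dot f=Pf-\tfrac12\alpha^2h,\qquad \dot h=-(1-P)h+\tfrac12\beta^2f.
  \end{equation}
  The first formula is \eqref{eq:psidot} at $z=\lambda$.
  For the mirror image $\check m$, the values of $f$, $h$, $v$, $P$, $\alpha^2$
  at $-x$ equal the values of $ch$, $f/c$, $v$, $1-P$, $c^2\beta^2$ for $m$ at $x$.
  In particular, reflection reverses the vector field \eqref{eq:flow},
  and the first formula for $\check m$ is the second one for $m$.

  From \eqref{eq:fhdot} we get $\dot v=(2P-1)v$.
  Differentiating the first relation in \eqref{eq:brackets1} gives
  \begin{equation*}
    (\lambda-z)\dot I=[\dot\psi,h]+[\psi,\dot h]
    =z\beta^2J-(1-P)(\lambda-z)I-\tfrac12\beta^2(\lambda+z)J,
  \end{equation*}
  so that $\dot I=-(1-P)I-\frac12\beta^2J$.
  At $z=\lambda$ we have $\lambda I=P$ and $\lambda J=\frac12\alpha^2$,
  and therefore $\dot P=-P(1-P)-\frac14\alpha^2\beta^2$. Altogether,
  \begin{equation}
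    \label{eq:Rdot}
    \dot R=\dot P+\tfrac12(2P-1)v'=-R(1-R)-\tfrac14(v')^2-\tfrac14\alpha^2\beta^2.
  \end{equation}
  By \eqref{eq:vR} and \eqref{eq:Rdot}, $v\le-4\dot R$.

  Now fix $x$. Each $x_i$ is strictly increasing in $\theta$, since $v>0$.
  So $x$ lies in a gap for all but at most $n$ values of $\theta$.
  At those values $R(x)$ is still continuous in $\theta$, because the smooth
  expressions for $R$ on two adjacent gaps agree at their common endpoint.
  As $0\le R\le1$, integration of $v\le-4\dot R$ finishes the proof.
\end{proof}

\begin{example}
  For $n=1$ we have $x_1=\theta$ and $v=e^{-\abs{x-\theta}}$.
  The integral in Lemma~\ref{lem:integral} is then equal to~$2$.
\end{example}

Corollary~\ref{cor:mdot} suggests how distances should be measured.

\begin{definition}
  \label{def:d}
  For measures $m$ and $\wt m$ on $\R$, not necessarily finite, let
  \begin{equation*}
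    d(m,\wt m)=\sup\Bigl\{\,\Bigl|\int\tau\,dm-\int\tau\,d\wt m\Bigr|
    \;:\;\tau\in C_c^\infty(\R),\ \norm{\B\tau}_{L^1}\le1\Bigr\}.
  \end{equation*}
\end{definition}

This is a metric with values in $[0,\infty]$.
Convergence in $d$ implies vague convergence,
and $d$ is lower semicontinuous under vague convergence of its two arguments.

\begin{theorem}[Stability]
  \label{thm:apriori}
  Let $m$ and $\wt m$ be discrete.
  \begin{enumerate}
  \item If they have the same eigenvalues, then
    \begin{equation}
      \label{eq:stab1}
      d(m,\wt m)\le\frac12\max_k\frac{\bigl|\log(\wt b_k/b_k)\bigr|}{\lambda_k}.
    \end{equation}
  \item If the spectral data of $\wt m$ are those of $m$ with the pair
    $(\lambda_k,b_k)$ deleted, then
    \begin{equation}
      \label{eq:stab2}
      d(m,\wt m)\le\frac2{\lambda_k}.
    \end{equation}
  \end{enumerate}
\end{theorem}

\begin{proof}
  By Corollary~\ref{cor:mdot} and Lemma~\ref{lem:product},
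  \begin{equation}
    \label{eq:derivative-bound}
    \abs{\frac{\partial}{\partial\log b_k}\int\tau\,dm}
    \le\frac1{2\lambda_k}\int v_k\abs{\B\tau}\,dx.
  \end{equation}
  To get \eqref{eq:stab1}, integrate along the straight segment from
  $(\log b_k)_{k=1}^n$ to $(\log\wt b_k)_{k=1}^n$ and use \eqref{eq:sumv}.

  For \eqref{eq:stab2}, let $b_k$ decrease to zero.
  All $U_l$, $V_l$ and $W_l$ then tend to the corresponding quantities for $\wt m$.
  By \eqref{eq:explicit}, the $n-1$ rightmost atoms tend to the atoms of $\wt m$,
  while $\xi_n\to-\infty$ because $U_n\to0$.
  So the measure tends vaguely to $\wt m$.
  Now integrate \eqref{eq:derivative-bound} over $\log b_k$,
  and apply Fubini's theorem and Lemma~\ref{lem:integral}.
\end{proof}

For finite measures, $d$ also controls the total mass and the wave profile.

\begin{lemma}
  \label{lem:d}
  There is an absolute constant $C_0$ such that
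  \begin{equation*}
    \bigl|\norm{m}-\norm{\wt m}\bigr|\le C_0\,d(m,\wt m),
    \qquad
    \sup_x\abs{u-\wt u}\le C_0\,H^{3/4}\,d(m,\wt m)^{1/4}
  \end{equation*}
  whenever $\norm{m},\norm{\wt m}\le H<\infty$.
\end{lemma}

\begin{proof}
  Let $\sigma_r\in C_c^\infty(\R)$ equal $1$ on $[-r,r]$ and fall off to zero
  with a fixed profile at both ends.
  Since $\B$ annihilates constants, $\norm{\B\sigma_r}_{L^1}$ does not depend on $r$.
  Letting $r\to\infty$ gives the first inequality.

  Let $\rho_\delta$ be a standard mollifier supported in $[-\delta,\delta]$,
  where $\delta\le1$, and let $\tau=\frac12e^{-\abs{x}}*\rho_\delta$.
  Then $\B\tau=4\rho_\delta'-\rho_\delta'''$ has $L^1$ norm at most $C_1\delta^{-3}$,
  and $\B(\sigma_r\tau)\to\B\tau$ in $L^1$.
  Test with the translates of $\sigma_r\tau$ and let $r\to\infty$.
  Since $u-\wt u$ has Lipschitz constant at most $H$, we get
  $\abs{u-\wt u}\le H\delta+C_1\delta^{-3}d$, where $d=d(m,\wt m)$.
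  If $0<d\le H$, take $\delta=(d/H)^{1/4}$.
  If $d>H$, use $\abs{u-\wt u}\le H$.
\end{proof}

\subsection{The spectral problem for a finite measure}

\begin{definition}
  Let $\mathcal{P}$ be the set of finite measures on $\R$, with weak convergence.
  Let $\mathcal{R}$ be the set of sequences $(\lambda_k,b_k)_{k=1}^K$,
  where $0\le K\le\infty$, such that
  \begin{equation*}
    0<\lambda_1<\lambda_2<\cdots,\qquad \sum_k\frac1{\lambda_k}<\infty,\qquad b_k>0.
  \end{equation*}
  Convergence to such a sequence means that $\sum_k 1/\lambda_k$ converges
  to the right value and that, for each finite $k\le K$,
  the $k$th pair eventually exists and tends to $(\lambda_k,b_k)$.
\end{definition}

Throughout, continuity of a map means sequential continuity.

\begin{theorem}
  \label{thm:forward-finite}
  Let $m\in\mathcal{P}$. Its eigenvalues $\lambda_1<\lambda_2<\cdots$
  are positive and simple, and
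  \begin{equation}
    \label{eq:trace}
    A(z)=\prod_k\Bigl(1-\frac z{\lambda_k}\Bigr),
    \qquad
    \sum_k\frac1{\lambda_k}=\frac{\norm{m}}2.
  \end{equation}
  The norming constants
  \begin{equation}
    \label{eq:norming}
    b_k=\frac1{\abs{A'(\lambda_k)}}
    \Bigl(\frac1{2\lambda_k}\int\psi(x;\lambda_k)^2\,dm(x)\Bigr)^{1/2}
  \end{equation}
  are finite and positive, and they equal the residues in \eqref{eq:residues}
  when $m$ is discrete.
  The map $\mathcal{S}:\mathcal{P}\to\mathcal{R}$, $m\mapsto(\lambda_k,b_k)$,
  is continuous.
\end{theorem}

\begin{proof}
  For discrete $m$, formula \eqref{eq:norming} follows from $b_k=B(\lambda)/c>0$
  and \eqref{eq:totals}.
  In that case \eqref{eq:sumv} and \eqref{eq:product} also show that each
  eigenvalue $\lambda$ satisfies
  \begin{equation}
    \label{eq:two-bounds}
    \abs{\psi(x;\lambda)\chi(x;\lambda)}\le3\lambda\abs{A'(\lambda)},
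    \qquad
    \sup_xf^2\le2\lambda\int f^2\,dm,
  \end{equation}
  where $f=\psi(\cdot\,;\lambda)$.

  If $m_j\to m$ weakly, then \eqref{eq:psi-series} and \eqref{eq:A-series} show that
  $A_j$, $\psi_j$, $\chi_j$ tend to $A$, $\psi$, $\chi$, locally uniformly in $(x,z)$.
  Take the $m_j$ discrete to begin with.
  By Hurwitz's theorem and $A(0)=1$, each zero $\lambda$ of $A$ is positive
  and is a limit of zeros $\lambda^{(j)}$ of $A_j$.
  The first bound in \eqref{eq:two-bounds} passes to the limit.
  Its left-hand side is not identically zero: $\psi>0$ near $-\infty$,
  and $\chi$ cannot vanish on an interval, by uniqueness for the initial value problem.
  So $A'(\lambda)\ne0$.

  Let $f_j=\psi_j(\cdot\,;\lambda^{(j)})$. By tightness there is an $r$ with
  $2\lambda^{(j)}m_j(\{\abs{x}>r\})\le\frac12$ for all $j$.
  The second bound in \eqref{eq:two-bounds} then gives
  \begin{equation*}
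    \sup_xf_j^2\le4\lambda^{(j)}\int_{[-r,r]}f_j^2\,dm_j,
  \end{equation*}
  which is bounded in $j$. Hence $\int f_j^2\,dm_j\to\int f^2\,dm<\infty$,
  and \eqref{eq:two-bounds} holds for $m$.
  The integral is positive. Otherwise \eqref{eq:volterra} would give $f=e^x$,
  so that $m=0$ and $A$ would have no zeros.
  Since \eqref{eq:two-bounds} is now known on all of $\mathcal{P}$,
  the same argument shows that each pair $(\lambda_k,b_k)$ is continuous
  along arbitrary weakly convergent sequences.

  It remains to prove \eqref{eq:trace}.
  Discrete approximation and Fatou's lemma give $\sum1/\lambda_k\le\norm{m}/2$.
  Since $A$ has finite exponential type, Hadamard's theorem yields
  \begin{equation*}
    A(-\zeta)=e^{a\zeta}\prod_k\Bigl(1+\frac\zeta{\lambda_k}\Bigr),
    \qquad a=\frac{\norm{m}}2-\sum_k\frac1{\lambda_k}\ge0.
  \end{equation*}
  Partition $\R$ into the two half-lines outside $[-r,r]$ and finitely many
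  intervals of length at most $\delta\le1$.
  In \eqref{eq:A-series}, integrate over $t_1<\dots<t_p$ and drop the factors
  $\kappa$ that link different pieces.
  This gives $A(-\zeta)\le\prod_EA_E(-\zeta)$ for $\zeta>0$,
  where $A_E$ belongs to the restriction of $m$ to the piece $E$.
  For the half-lines, $A_E(-\zeta)\le e^{\zeta m(E)/2}$.
  On the short pieces $\kappa\le\delta^2$,
  so $A_E(-\zeta)\le\delta^{-2}e^{\zeta\delta^2m(E)/2}$.
  Letting $\zeta\to\infty$, we find $2a\le m(\{\abs{x}>r\})+\delta^2\norm{m}$.
  Since $r$ and $\delta$ are arbitrary, $a=0$.
\end{proof}

\subsection{Inversion of the spectral map}

Given data in $\mathcal{R}$ and a finite $n\le K$, let
\begin{equation*}
  m^{(n)}=m\Bigl[\,\sum_{k=1}^nb_k\delta_{\lambda_k}\Bigr]
\end{equation*}
be the discrete measure \eqref{eq:explicit} built from the first $n$ pairs.

\begin{theorem}[Inverse of $\mathcal{S}$]
  \label{thm:inverse-finite}
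  The map $\mathcal{S}:\mathcal{P}\to\mathcal{R}$ is a bijection,
  and its inverse is continuous.
  The measure $m$ with spectral data $(\lambda_k,b_k)$ satisfies
  \begin{equation}
    \label{eq:truncation}
    d\bigl(m,m^{(n)}\bigr)\le2\sum_{k>n}\frac1{\lambda_k}.
  \end{equation}
\end{theorem}

\begin{proof}
  For discrete $m$, \eqref{eq:truncation} follows by applying \eqref{eq:stab2} repeatedly.
  For general $m$, choose discrete $m_j\to m$.
  By Theorem~\ref{thm:forward-finite}, the first $n$ pairs converge,
  and so do the sums $\sum_{k>n}1/\lambda_k$.
  Thus $m_j^{(n)}\to m^{(n)}$, and lower semicontinuity of $d$ gives
  \eqref{eq:truncation}. In particular, $\mathcal{S}$ is injective.

  Data with $K<\infty$ are attained by Theorem~\ref{thm:LS}.
  If $K=\infty$, the measures $m^{(n)}$ have bounded mass by \eqref{eq:trace},
  and they form a Cauchy sequence for $d$ by \eqref{eq:stab2}.
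  They therefore converge vaguely to a finite measure $m$,
  and $d(m,m^{(n)})\to0$ by lower semicontinuity.
  Lemma~\ref{lem:d} shows that the total masses converge,
  so the convergence is weak.
  By Theorem~\ref{thm:forward-finite}, $m$ has the prescribed data.

  Finally, suppose that $\mathcal{S}(m_j)\to\mathcal{S}(m)$.
  Then $m_j^{(n)}\to m^{(n)}$ for each finite $n\le K$,
  and \eqref{eq:truncation} gives, for $\tau\in C_c^\infty(\R)$,
  \begin{equation*}
    \limsup_{j\to\infty}\abs{\int\tau\,dm_j-\int\tau\,dm}
    \le4\norm{\B\tau}_{L^1}\sum_{k>n}\frac1{\lambda_k}.
  \end{equation*}
  So $m_j\to m$ vaguely. The total masses converge by \eqref{eq:trace},
  and hence $m_j\to m$ weakly.
\end{proof}

\begin{remark}
  The bound \eqref{eq:truncation} is sharp up to a constant for every $m$.
  Indeed, Lemma~\ref{lem:d} and \eqref{eq:trace} give
  $d(m,m^{(n)})\ge2C_0^{-1}\sum_{k>n}1/\lambda_k$.
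\end{remark}

Existence and uniqueness of global solutions with momentum in $\mathcal{P}$
are due to Escher, Liu and Yin \cite{ely}. We can now write these solutions down.

\begin{corollary}[The general solution]
  \label{cor:solution}
  Let $m_0\in\mathcal{P}$ have spectral data $(\lambda_k,b_k)$.
  The weak solution of the DP equation with initial momentum $m_0$ is
  $u(\cdot,t)=\frac12e^{-\abs{x}}*m(t)$, where
  \begin{equation*}
    m(t)=\mathcal{S}^{-1}\bigl((\lambda_k,b_ke^{t/\lambda_k})_k\bigr).
  \end{equation*}
  If $u^{(n)}$ is the $n$-peakon solution built from the first $n$ pairs, then
  \begin{equation}
    \label{eq:uniform}
    \sup_{(x,t)\in\R^2}\bigl|u-u^{(n)}\bigr|
    \le C_0\,\norm{m_0}^{3/4}\Bigl(2\sum_{k>n}\frac1{\lambda_k}\Bigr)^{1/4}.
  \end{equation}
\end{corollary}

\begin{proof}
  Define $u$ by the stated formula.
  Then \eqref{eq:uniform} follows from \eqref{eq:trace}, \eqref{eq:truncation}
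  and Lemma~\ref{lem:d}.
  The multi-peakons $u^{(n)}$ satisfy \eqref{eq:weakDP},
  and so does their uniform limit.
  Both $u$ and $u_x$ are bounded, and then \eqref{eq:weakDP} bounds $u_t$.

  For completeness we recall why the solution is unique.
  If $\wt u$ is another one, then $q=u-\wt u$ satisfies
  \begin{equation*}
    q_t+uq_x=-\wt u_xq-\tfrac34\bigl(e^{-\abs{x}}\bigr)'*\bigl((u+\wt u)q\bigr)
  \end{equation*}
  almost everywhere.
  On a strip, the right-hand side is at most a constant times $\sup_x\abs{q}$.
  Integrating along the bi-Lipschitz flow of $u$ and applying Gronwall's
  inequality, we get $q=0$.
\end{proof}

\subsection{Resolution into peakons}

\begin{theorem}[Asymptotics]
  \label{thm:resolution}
  Let $u$ be the weak solution of the DP equation whose initial momentum is
  an arbitrary finite measure $m_0\ge0$, with spectral data $(\lambda_k,b_k)$.
  Define $a_k^\pm$ by \eqref{eq:phases}, with $i$ ranging over all the eigenvalues. Then
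  \begin{equation*}
    \lim_{t\to\pm\infty}\;\sup_{x\in\R}\;
    \Bigl|u(x,t)-\sum_k\frac1{\lambda_k}\,e^{-\abs{x-t/\lambda_k-a_k^\pm}}\Bigr|=0.
  \end{equation*}
\end{theorem}

\begin{proof}
  If $K<\infty$, then $m_0$ is discrete by \eqref{eq:truncation},
  and Theorem~\ref{thm:LS} applies. So let $K=\infty$.
  The series for $a_k^-$ converges, since its $i$th term is $O(1/\lambda_i)$.
  Thus the phases $a_{k,n}^\pm$ of $u^{(n)}$ tend to $a_k^\pm$ as $n\to\infty$.
  By Theorem~\ref{thm:LS}, the upper limit of the supremum in question is at most
  \begin{equation*}
    \sup_{\R^2}\bigl|u-u^{(n)}\bigr|
    +\sum_{k\le n}\frac{\min\bigl(1,|a_{k,n}^\pm-a_k^\pm|\bigr)}{\lambda_k}
    +\sum_{k>n}\frac1{\lambda_k}
  \end{equation*}
  for every $n$. This tends to zero as $n\to\infty$,
  by \eqref{eq:uniform} and dominated convergence.
\end{proof}

\section{The general cubic string}
\label{sec:string}

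We turn to the problem \eqref{eq:cubic}. The mass near $y=-1$ will be
unrestricted, so the corresponding momentum need no longer be finite.

\subsection{Transformation to a half-line}

By \cite[Section~3.1]{ls}, the substitution
\begin{equation}
  \label{eq:liouville}
  y=\tanh\frac x2,\qquad \psi=\frac{2\phi}{1-y^2},\qquad dm=\frac{(1-y^2)^2}4\,dg
\end{equation}
turns $-\phi_{yyy}=zg\phi$ into $D\psi=z\psi m$.
A third coordinate will be convenient:
\begin{equation}
  \label{eq:halfline}
  s=2e^{-x}=2\,\frac{1-y}{1+y},\qquad
  \phi(y)=\frac{(1+y)^2}4\,\Phi(s),\qquad
  d\omega=\frac{e^x}2\,dm.
\end{equation}
Thus $\Phi=2e^{-x}\psi$, and $\omega$ is a measure on the half-line $0<s<\infty$.
With $z=-\zeta$ the equation becomes
\begin{equation}
  \label{eq:Phi}
  s\,\Phi'''=-\zeta\,\Phi\,\omega,
\end{equation}
and $\phi_y(1)/\phi(1)=1-\Phi'(0)/\Phi(0)$.
For a discrete string, the two boundary conditions at $y=-1$ say precisely
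that $\Phi$ is bounded as $s\to\infty$.

\begin{definition}
  \label{def:admissible}
  A measure $g$ on $(-1,1)$ is an \emph{admissible string} if
  \begin{equation}
    \label{eq:admissible}
    \int_{[0,1)}(1-y)\,dg(y)<\infty,
  \end{equation}
  or equivalently if $M(a)=\omega((0,a])$ is finite for all $a>0$.
  For admissible strings, $g_j\to g$ means that
  $\int\tau\,d\omega_j\to\int\tau\,d\omega$ for every continuous $\tau$
  with compact support in $[0,\infty)$.
\end{definition}

Every admissible string is a limit of discrete ones.

\begin{remark}
  Condition \eqref{eq:admissible} is necessary for a Weyl function to exist.
  Suppose that for some real $z\ne0$ a real solution $\phi$ has a finite nonzero
  limit at $y=1$, and that $\phi_y$ stays bounded there.
  Integrating the equation twice then gives \eqref{eq:admissible}.
\end{remark}

\subsection{The Weyl function}

\begin{lemma}
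  \label{lem:weyl-solution}
  For an admissible string and $\zeta>0$, equation \eqref{eq:Phi} has exactly one
  bounded nonnegative solution with $\Phi(0+)=1$.
  The number $F(\zeta)=-\Phi'(0+)$ satisfies
  \begin{equation}
    \label{eq:F-bounds}
    \zeta\bigl(1-aF(\zeta)\bigr)M(a)\le F(\zeta)\le\zeta M(a)+\frac2a
    \qquad(a>0).
  \end{equation}
  If $g_j\to g$, then $F_j(\zeta)\to F(\zeta)$.
\end{lemma}

\begin{proof}
  Let $\Phi$ be such a solution. Then $\Phi''$ is nonincreasing,
  and boundedness of $\Phi$ forces $\Phi''(\infty)=\Phi'(\infty)=0$. Hence
  \begin{equation*}
    \Phi(s)=\Phi(\infty)+\frac\zeta2\int_{(s,\infty)}\frac{(t-s)^2}t\,\Phi(t)\,d\omega(t),
  \end{equation*}
  so $\Phi$ is convex and nonincreasing.
  Letting $s\to0$ gives $\frac\zeta2\int t\,\Phi\,d\omega\le1$, and
  \begin{equation}
    \label{eq:F-integral}
    F(\zeta)=\zeta\int\Phi\,d\omega,
    \qquad
    \zeta\int_{(a,\infty)}\Phi\,d\omega\le\frac2a.
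  \end{equation}
  Together with $1-sF(\zeta)\le\Phi(s)\le1$, this proves \eqref{eq:F-bounds}.
  Dominated convergence also shows that
  $s\,\Phi''(s)=\zeta\int_{(s,\infty)}(s/t)\,\Phi\,d\omega\to0$ as $s\to0$.

  Let $\eta$ be the difference of two such solutions,
  and put $E=2\eta\eta''-(\eta')^2$.
  Then $dE=-2\zeta s^{-1}\eta^2\,d\omega$.
  Since $\eta=O(s)$ near zero, we also have $E(0+)=-\eta'(0+)^2\le0=E(\infty)$.
  So $\eta$ vanishes $\omega$-almost everywhere, and $\eta'''=0$.
  A bounded polynomial that vanishes at zero is zero, which proves uniqueness.

  For a discrete string, \eqref{eq:psi-series} shows that
  $\Phi=e^{-x}\psi(x;-\zeta)/A(-\zeta)$ is a solution of the required kind.
  Suppose that $g_j\to g$ and that each $g_j$ has such a solution $\Phi_j$.
  By \eqref{eq:F-bounds} and convexity, the $\Phi_j$ are uniformly Lipschitz.
  A subsequence converges locally uniformly on $[0,\infty)$,
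  and any such limit is a solution of the required kind for $g$.
  Taking the $g_j$ discrete proves existence.
  By uniqueness the whole sequence converges,
  and \eqref{eq:F-integral} gives $F_j(\zeta)\to F(\zeta)$.
\end{proof}

\begin{definition}
  The \emph{Weyl function} of an admissible string is $W(z)=1+F(-z)$ for $z<0$.
  Let $\mathcal{N}$ be the set of measures $\mu$ on $(0,\infty)$ with
  $\int d\mu/(1+\lambda)<\infty$.
  In $\mathcal{N}$, convergence $\mu_j\to\mu$ means weak convergence
  of the finite measures $d\mu_j/(1+\lambda)$ to $d\mu/(1+\lambda)$.
\end{definition}

For a discrete string, \eqref{eq:residues} gives
\begin{equation}
  \label{eq:F-discrete}
  F(\zeta)=-\frac{B(-\zeta)}{2A(-\zeta)}=\sum_{k=1}^n\frac{\zeta\,b_k}{\zeta+\lambda_k},
\end{equation}
so that $W$ agrees with the Weyl function of \cite{ls}.

\begin{theorem}
  \label{thm:forward-string}
  Each admissible string has a unique \emph{spectral measure} $\mu\in\mathcal{N}$
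  such that
  \begin{equation}
    \label{eq:W}
    \frac{W(z)}z=\frac1z+\int\frac{d\mu(\lambda)}{z-\lambda}.
  \end{equation}
  If $g_j\to g$, then $\mu_j\to\mu$.
\end{theorem}

\begin{proof}
  Uniqueness follows from the Stieltjes inversion formula.
  Suppose that $g_j\to g$ and that \eqref{eq:W} is known for each $g_j$.
  The measures $d\mu_j/(1+\lambda)$ have total mass $F_j(1)$, which is bounded.
  Any weak limit point $\sigma$ on the compact interval $[0,\infty]$ satisfies
  \begin{equation*}
    F(\zeta)=\int_{[0,\infty]}\frac{\zeta(1+\lambda)}{\zeta+\lambda}\,d\sigma(\lambda).
  \end{equation*}
  The upper bound in \eqref{eq:F-bounds} shows that $F(0+)=0$,
  and that $F(\zeta)/\zeta\to0$ as $\zeta\to\infty$.
  So $\sigma$ has no mass at $0$ or $\infty$,
  and $d\mu=(1+\lambda)\,d\sigma$ satisfies \eqref{eq:W}.
  By uniqueness, $\mu_j\to\mu$.
  In view of \eqref{eq:F-discrete}, we may apply this first to discrete $g_j$,
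  which proves existence, and then to arbitrary $g_j$.
\end{proof}

\begin{example}
  The density $g(y)=64/(1+y)^6$ corresponds to $d\omega=s\,ds$.
  Here $\Phi=\exp(-\zeta^{1/3}s)$, so $W(z)=1+(-z)^{1/3}$ and
  $d\mu=\frac{\sqrt3}{2\pi}\lambda^{-2/3}d\lambda$.
  The spectral measure of this string is absolutely continuous,
  and its support is the whole half-line.
\end{example}

\section{Inverse problem for the general cubic string}
\label{sec:inverse}

We must show that each $\mu\in\mathcal{N}$ belongs to one and only one
admissible string.
The formulas \eqref{eq:explicit} cannot be applied to $\mu$ itself,
since its moments may be infinite.
We apply them to $e^{-\eps\lambda}d\mu$ instead,
and use \eqref{eq:stab1} to control the effect of the damping.

\subsection{Compactness}

\begin{lemma}
  \label{lem:compact}
  Let $g_j$ be admissible strings whose spectral measures are at most $\mu_j$,
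  where $\mu_j\to\mu$ in $\mathcal{N}$.
  Then $\sup_jM_j(a)<\infty$ for every $a>0$,
  and some subsequence of $g_j$ converges to an admissible string.
\end{lemma}

\begin{proof}
  Put $G(\zeta)=\int\zeta(\zeta+\lambda)^{-1}d\mu$,
  so that $\limsup_jF_j(\zeta)\le G(\zeta)$.
  By the lower bound in \eqref{eq:F-bounds},
  \begin{equation*}
    \limsup_{j\to\infty}M_j(a)\le\frac{2G(\zeta)}\zeta
    \qquad\text{whenever $aG(\zeta)<\tfrac12$}.
  \end{equation*}
  Since $G(0+)=0$, this bounds $M_j(a)$ for every $a$.
  So a subsequence of $\omega_j$ converges vaguely on $[0,\infty)$.
  Since $G(\zeta)/\zeta\to0$ as $\zeta\to\infty$,
  the same inequality gives $\lim_{a\to0}\limsup_jM_j(a)=0$.
  Hence the limit has no mass at $s=0$.
\end{proof}

\subsection{Damped spectral measures}

For $\mu\in\mathcal{N}$ and $\eps>0$, write $d\mu^\eps=e^{-\eps\lambda}d\mu$.
This measure is finite, and so are all its moments.
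The main point of the next proof is that the atoms in \eqref{eq:explicit}
cannot accumulate. It is in the spirit of Carleman's criterion for the
classical moment problem.

\begin{proposition}
  \label{prop:damped}
  Let $\mu\in\mathcal{N}$ and $\eps>0$.
  Then \eqref{eq:explicit} defines a locally finite measure $m[\mu^\eps]$.
  If $\mu_j\to\mu$ in $\mathcal{N}$ and the $\mu_j$ are discrete,
  then $m[\mu_j^\eps]\to m[\mu^\eps]$ vaguely.
\end{proposition}

\begin{proof}
  Every $\mu$ is the limit of such a sequence, so we prove both claims together.
  A superscript $j$ marks the quantities of Definition~\ref{def:UVW} for
  $\nu=\mu_j^\eps$. Those without a superscript belong to $\mu^\eps$.

  After multiplication by $\prod_i(1+t_i)e^{-\eps t_i}$, the integrands defining
  $U_k$ and $V_k$ are bounded and continuous.
  Hence $U_k^j\to U_k$, $V_k^j\to V_k$ and $W_k^j\to W_k$ for every $k$.
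  Since $\mu_j^\eps\le\mu_j$, Lemma~\ref{lem:compact} and \eqref{eq:halfline} show that
  \begin{equation*}
    H_r=\sup_jm[\mu_j^\eps]\bigl([r,\infty)\bigr)<\infty\qquad(r\in\R).
  \end{equation*}

  Let $k\le K$ be finite. Then $U_k>0$, so $\mu_j$ has at least $k$ atoms for
  large $j$, and $\xi_k^j\to\xi_k$.
  The weights $w_k^j$ are therefore bounded.
  Their numerators in \eqref{eq:explicit} have a positive limit,
  so their denominators do too.
  It follows that $W_k>0$ and $w_k^j\to w_k$.
  If $K<\infty$, then $U_{K+1}^j\to0$, so all the remaining atoms of
  $m[\mu_j^\eps]$ tend to $-\infty$, and we are done.

  If $K=\infty$, it suffices to show that for each $r$ the number of atoms of
  $m[\mu_j^\eps]$ in $[r,\infty)$ is bounded independently of $j$.
  Fix $j$, drop it from the superscripts, and suppose that $\xi_k\ge r$ with $k\ge2$.
  Put $\ell_i=W_i/(U_iV_i)$. Then $0<\ell_k\le1$, and
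  \begin{equation*}
    0<\ell_i=1-e^{\xi_{i+1}-\xi_i}\le\xi_i-\xi_{i+1}\qquad(i<k).
  \end{equation*}
  A telescoping product and the inequality of arithmetic and geometric means give
  \begin{equation}
    \label{eq:telescope}
    \frac{U_k}{V_k}=w_1\cdots w_k\,(\ell_1\cdots\ell_{k-1})^2\,\ell_k
    \le\Bigl(\frac{H_r}k\Bigr)^k\Bigl(\frac{\xi_1-r}{k-1}\Bigr)^{2k-2}.
  \end{equation}
  In the integral defining $V_k$ we may assume, at the cost of a factor $k$,
  that $t_k$ is the largest variable.
  Then $(t_k-t_i)^2/(t_k+t_i)\le t_k$, and so
  \begin{equation*}
    \frac{V_k}{V_{k-1}}\le\int\lambda^ke^{-\eps\lambda}\,d\mu_j(\lambda)\le(C_2k)^k.
  \end{equation*}
  Here $C_2$ is independent of $j$ and $k$,
  because $\int d\mu_j/(1+\lambda)$ is bounded.
  Multiplying by \eqref{eq:telescope}, we obtain
  \begin{equation*}
    e^r\le\frac{U_k}{V_{k-1}}\le(C_2H_r)^k\Bigl(\frac{\xi_1-r}{k-1}\Bigr)^{2k-2}.
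  \end{equation*}
  The numbers $\xi_1=\log U_1$ are bounded above uniformly in $j$.
  So the right-hand side tends to zero as $k\to\infty$, uniformly in $j$,
  and this bounds $k$.
\end{proof}

\subsection{Solution of the inverse problem}

\begin{theorem}[Krein's theorem for the cubic string]
  \label{thm:krein}
  The map $g\mapsto\mu$ defined by \eqref{eq:W} is a bijection from the set of
  admissible strings onto $\mathcal{N}$, and it is continuous in both directions.
  If $m$ corresponds to $g$ through \eqref{eq:liouville}, then
  \begin{equation}
    \label{eq:reconstruction}
    d\bigl(m,\,m[\mu^\eps]\bigr)\le\frac\eps2\qquad\text{for all $\eps>0$},
  \end{equation}
  where $m[\mu^\eps]$ is given by the explicit formulas \eqref{eq:explicit}.
\end{theorem}

\begin{proof}
  Let $g$ be admissible, and choose discrete strings $g_j\to g$.
  Then $m_j\to m$ vaguely, and $\mu_j\to\mu$ by Theorem~\ref{thm:forward-string}.
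  By \eqref{eq:F-discrete} and Theorem~\ref{thm:LS}, $m_j=m[\mu_j]$.
  The measure $m[\mu_j^\eps]$ has the same eigenvalues as $m_j$,
  with each residue $b_k$ multiplied by $e^{-\eps\lambda_k}$.
  Hence \eqref{eq:stab1} gives $d(m_j,m[\mu_j^\eps])\le\eps/2$.
  Proposition~\ref{prop:damped} and lower semicontinuity of $d$ now yield
  \eqref{eq:reconstruction}.
  Letting $\eps\to0$, we see that $\mu$ determines $m$, and hence $g$.

  Next let $\mu\in\mathcal{N}$, and choose discrete $\mu_j\to\mu$.
  By Theorem~\ref{thm:LS} these are the spectral measures of discrete strings.
  By Lemma~\ref{lem:compact}, a subsequence of these strings converges to an
  admissible string. Its spectral measure is $\mu$,
  by Theorem~\ref{thm:forward-string}. So the map is onto.

  Finally, let $g_j$ and $g$ be admissible strings with $\mu_j\to\mu$.
  By the same two results, every subsequence of $g_j$ has a further subsequence
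  converging to a string with spectral measure $\mu$.
  That string is $g$, so $g_j\to g$.
\end{proof}

Written in the original variables, the reconstruction takes the following form.

\begin{corollary}
  Let $U_k$, $V_k$, $W_k$ be computed from $e^{-\eps\lambda}d\mu$
  as in Definition~\ref{def:UVW}.
  The admissible string with spectral measure $\mu$ is
  \begin{equation*}
    g=\lim_{\eps\to0}\;\sum_{k=1}^K\frac{(U_k+V_{k-1})^4}{2\,W_{k-1}W_k}\,\delta_{y_k},
    \qquad
    y_k=\frac{U_k-V_{k-1}}{U_k+V_{k-1}},
  \end{equation*}
  in the sense of vague convergence on $(-1,1)$.
\end{corollary}

\begin{proof}
  Insert \eqref{eq:explicit} into \eqref{eq:liouville} and use \eqref{eq:reconstruction}.
\end{proof}

\begin{remark}
  Neither of Theorems~\ref{thm:inverse-finite} and~\ref{thm:krein} contains the other.
  The first covers the strings with $\int(1-y^2)^2\,dg<\infty$.
  These have discrete spectrum, but they may be too heavy near $y=1$
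  to have a Weyl function.
  The second allows arbitrary mass near $y=-1$.
  For finitely many point masses, both reduce to the bijection of \cite{ls}.
\end{remark}

\appendix
\section{Appendix: Identities for the bracket}
\label{sec:app}

\begin{lemma}
  Let $f$, $h$, $p$ be twice differentiable on an interval,
  and let $v=f'h-fh'$. Then the bracket \eqref{eq:bracket} satisfies
  \begin{gather}
    \label{eq:id1}
    v^2=2fh\,[f,h]-h^2[f,f]-f^2[h,h],\\
    \label{eq:id2}
    f\,[p,h]-h\,[p,f]=p'v-pv'.
  \end{gather}
  If $f=f_+e^x+f_0+f_-e^{-x}$ and $h=h_+e^x+h_0+h_-e^{-x}$, then
  \begin{equation}
    \label{eq:id0}
    [f,h]=2(f_+h_-+f_-h_+)-f_0h_0,
  \end{equation}
  and $v=Xe^x+Y+Ze^{-x}$ with
  \begin{equation}
    \label{eq:id3}
    4XZ-Y^2=[f,f]\,[h,h]-[f,h]^2.
  \end{equation}
\end{lemma}

\begin{proof}
  On the right-hand side of \eqref{eq:id1}, the terms containing second derivatives
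  cancel, and so do the terms without derivatives.
  What remains is $h^2(f')^2-2fhf'h'+f^2(h')^2=v^2$.
  The left-hand side of \eqref{eq:id2} reduces in the same way to
  $p'(f'h-fh')-p\,(f''h-fh'')$.

  For \eqref{eq:id0}, note that $[e^x,e^{-x}]=2$ and $[1,1]=-1$,
  while the brackets of all other pairs taken from $e^x$, $1$, $e^{-x}$ vanish.
  Expanding $v$ gives
  \begin{equation*}
    X=f_+h_0-f_0h_+,\qquad Y=2(f_+h_--f_-h_+),\qquad Z=f_0h_--f_-h_0.
  \end{equation*}
  Both sides of \eqref{eq:id3} are then equal to
  \begin{equation*}
    4f_0h_0(f_+h_-+f_-h_+)-4f_+f_-h_0^2-4h_+h_-f_0^2-4(f_+h_--f_-h_+)^2.
    \qedhere
  \end{equation*}
\end{proof}

\begin{thebibliography}{99}

\bibitem{bss}
R.~Beals, D.~H. Sattinger and J.~Szmigielski,
Multipeakons and the classical moment problem,
\emph{Adv. Math.} 154 (2000), 229--257.

\bibitem{bgs}
M.~Bertola, M.~Gekhtman and J.~Szmigielski,
Cubic string boundary value problems and Cauchy biorthogonal polynomials,
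\emph{J. Phys. A} 42 (2009); arXiv:0904.2188.

\bibitem{bondarenko}
N.~P. Bondarenko,
Inverse spectral problem for the third-order differential equation,
arXiv:2303.13124.

\bibitem{chang}
X.-K. Chang,
On isospectral flows related to (dual) cubic strings: Novikov, DP peakons and
B,~C-Toda lattices, arXiv:2509.04828.

\bibitem{cek}
X.-K. Chang, J.~Eckhardt and A.~Kostenko,
Infinite-peakon solutions of the Camassa--Holm equation, arXiv:2509.23826.

\bibitem{cil}
A.~Constantin, R.~I. Ivanov and J.~Lenells,
Inverse scattering transform for the Degasperis--Procesi equation,
\emph{Nonlinearity} 23 (2010); arXiv:1205.4754.

\bibitem{dhh}
A.~Degasperis, D.~D. Holm and A.~N.~W. Hone,
A new integrable equation with peakon solutions,
\emph{Theoret. and Math. Phys.} 133 (2002), 1463--1474.

\bibitem{dp}
A.~Degasperis and M.~Procesi,
Asymptotic integrability, in \emph{Symmetry and Perturbation Theory},
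World Scientific, 1999, 23--37.

\bibitem{dymmckean}
H.~Dym and H.~P. McKean,
\emph{Gaussian Processes, Function Theory, and the Inverse Spectral Problem},
Academic Press, 1976.

\bibitem{et}
J.~Eckhardt and G.~Teschl,
On the isospectral problem of the dispersionless Camassa--Holm equation,
\emph{Adv. Math.} 235 (2013), 469--495.

\bibitem{ely}
J.~Escher, Y.~Liu and Z.~Yin,
Global weak solutions and blow-up structure for the Degasperis--Procesi equation,
\emph{J. Funct. Anal.} 241 (2006), 457--485.

\bibitem{hls}
A.~N.~W. Hone, H.~Lundmark and J.~Szmigielski,
Explicit multipeakon solutions of Novikov's cubically nonlinear integrable
Camassa--Holm type equation,
\emph{Dyn. Partial Differ. Equ.} 6 (2009); arXiv:0903.3663.

\bibitem{kackrein}
I.~S. Kac and M.~G. Krein,
On the spectral functions of the string,
\emph{Amer. Math. Soc. Transl. Ser.~2} 103 (1974), 19--102.

\bibitem{kasahara}
Y.~Kasahara,
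Spectral theory of generalized second order differential operators and its
applications to Markov processes,
\emph{Japan. J. Math.} 1 (1975), 67--84.

\bibitem{kls}
J.~Kohlenberg, H.~Lundmark and J.~Szmigielski,
The inverse spectral problem for the discrete cubic string,
\emph{Inverse Problems} 23 (2007); arXiv:math/0611745.

\bibitem{linliu}
Z.~Lin and Y.~Liu,
Stability of peakons for the Degasperis--Procesi equation,
\emph{Comm. Pure Appl. Math.} 62 (2009), 125--146.

\bibitem{ls}
H.~Lundmark and J.~Szmigielski,
Degasperis--Procesi peakons and the discrete cubic string,
\emph{Int. Math. Res. Pap.} (2005), no.~2, 53--116; arXiv:nlin/0503036.

\bibitem{ls-survey}
H.~Lundmark and J.~Szmigielski,
A view of the peakon world through the lens of approximation theory,
\emph{Physica D} 440 (2022); arXiv:2203.12954.

\bibitem{mckean}
H.~P. McKean,
Fredholm determinants and the Camassa--Holm hierarchy,
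\emph{Comm. Pure Appl. Math.} 56 (2003), 638--680.

\bibitem{molinet}
L.~Molinet,
A rigidity result for the Holm--Staley $b$-family of equations with application
to the asymptotic stability of the Degasperis--Procesi peakon,
\emph{Nonlinear Anal. Real World Appl.} 50 (2019), 675--705.

\bibitem{pt}
J.~P\"oschel and E.~Trubowitz,
\emph{Inverse Spectral Theory}, Academic Press, 1987.

\bibitem{zwf}
X.~Zhou, Z.~Wang and E.~Fan,
Soliton resolution and asymptotic stability of $N$-solitons to the
Degasperis--Procesi equation on the line, arXiv:2212.01765.

\end{thebibliography}

\end{document}
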